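\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\dv}{\mathrm{div}\,}
\newcommand{\ord}{\mathrm{ord}\,}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\tnorm}[1]{|\!|\!| #1 |\!|\!|}
\newcommand{\dbl}[1]{[\![ #1 ]\!]}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}

\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{Asymptotic stability of the polytropic atmosphere for the three-dimensional compressible Euler equations with physical vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

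\begin{document}
\maketitle

\begin{abstract}
We study the three-dimensional compressible Euler equations with gravity and a physical vacuum free boundary, near the hydrostatic equilibrium of an isentropic atmosphere of infinite depth. For every adiabatic exponent $\gamma>1$, we prove that small, smooth, compactly supported, irrotational perturbations generate global smooth solutions. These solutions converge to the equilibrium at the sharp rate $t^{-1}$, and they scatter. No viscosity, damping, symmetry or hydrostatic approximation is assumed. The proof starts from a contact transformation of space-time in which the enthalpy is the vertical coordinate. It turns the free boundary problem into one degenerate wave equation in a half space. This equation carries infinitely many dispersive modes, and the coefficients of all their quadratic space-time resonances vanish by the orthogonality of Laguerre polynomials.

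\bigskip
{\par\noindent\bf Keywords:} Compressible Euler equations, Physical vacuum, Free boundary problem, Global existence, Asymptotic stability, Hodograph transformation, Space-time resonances
{\par\noindent\bf MSC2020:} 35Q31, 35R35, 35L80, 76N10, 86A10
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Inviscid flows with physical vacuum}

An inviscid isentropic gas under gravity obeys
\begin{equation*}\tag{CE}\label{CE}
\begin{cases}
\partial_t\rho+\dv(\rho u)=0,\\
\partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla\rho^\gamma=g\rho\,\vec e_3
\end{cases}
\qquad\text{in }\Omega(t)=\{\rho>0\}.
\end{equation*}
Here $\gamma>1$, and the boundary of $\Omega(t)$ moves with the gas. We write points as $(x,y)$, where $x\in\R^2$ is horizontal and $y$ is the \emph{depth}, so that $\vec e_3$ points downwards. Let
\[
\alpha:=\frac1{\gamma-1},\qquad h:=\frac{\gamma}{\gamma-1}\rho^{\gamma-1},\qquad U:=\partial_t+u\cdot\nabla .
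\]
After a change of units we have $g=1$. In terms of the enthalpy $h$, the system reads
\begin{equation}\label{eq:hu}
Uh+\tfrac1\alpha h\,\dv u=0,\qquad Uu+\nabla h=\vec e_3 .
\end{equation}
The hydrostatic equilibrium is
\begin{equation}\label{eq:equilibrium}
h=y,\qquad u=0,\qquad \Omega=\{y>0\}.
\end{equation}
Its enthalpy vanishes exactly to first order at the boundary. This is the physical vacuum singularity of T.-P. Liu \cite{Liu}, at which the theory of symmetric hyperbolic systems breaks down.

Local well-posedness with physical vacuum was established by Coutand and Shkoller \cite{CS} and Jang and Masmoudi \cite{JM}, and in Eulerian variables by Ifrim and Tataru \cite{IT}. The known global results in several dimensions rest on expansion or on dissipation. Expanding solutions were constructed in \cite{Sid17,HJ,SS}. With frictional damping, Zeng \cite{Zeng} proved the stability of the profile \eqref{eq:equilibrium} in a layer. For viscous flows with spherical symmetry, see \cite{LXZ16,CZZ}.

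Liu, Titi, and Xin \cite{LTX} proved the asymptotic stability of this profile for the compressible primitive equations, in which the vertical momentum equation is replaced by the hydrostatic balance, with a modified viscosity. Local solutions with the unmodified viscosity were obtained by Z\"ochling \cite{Zo}. In \cite[Section 1.1]{LTX}, the asymptotic stability of the profile for the Euler or Navier--Stokes equations themselves is posed as an open problem. We solve it here for the Euler equations, in the case of irrotational flows of infinite depth.

\bigskip

Without dissipation, decay can only come from dispersion. Near a constant state, dispersion is too weak: small, smooth, compactly supported data can form singularities in three dimensions, even for irrotational flows \cite{Sid85,CM}. Our result shows that this does not happen near \eqref{eq:equilibrium}. The sound speed grows with depth, so sound waves are refracted back to the surface. As found by Lamb \cite{Lamb}, they split into infinitely many trapped modes, with frequencies
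\begin{equation}\label{eq:dispersion}
\omega_n(k)=\sqrt{\kappa_n|k|},\qquad \kappa_n:=1+\frac{2n}{\alpha},\qquad n=0,1,2,\dots,\quad k\in\R^2 .
\end{equation}
Each mode disperses like a gravity wave on deep water. For incompressible water waves in three dimensions, global existence is due to Germain, Masmoudi, and Shatah \cite{GMS} and to Wu \cite{Wu}. There one has a single mode and no nontrivial three-wave resonances. Here we have to deal with infinitely many modes, with resonant triads, and with the degeneracy at the vacuum.

\subsection{The change of coordinates and a scalar wave equation}

For a potential flow, $u=(v,w)=\nabla\phi\in\R^2\times\R$, system \eqref{eq:hu} becomes
\begin{equation}\label{eq:potential}
h=y-\phi_t-\tfrac12|\nabla\phi|^2,\qquad E(\phi):=Uh+\tfrac1\alpha h\Delta\phi=0 .
\end{equation}
By a \emph{smooth flow} we mean a solution of \eqref{eq:potential} in $\Omega(t)=\{y>\zeta(t,x)\}$ with the following properties:
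\begin{itemize}
\item $\zeta$ and $\phi$ are $C^\infty$ up to the boundary, and vanish outside a bounded set, locally uniformly in time;
\item $h>0$ in $\Omega(t)$, while $h=0$ and $\partial_yh>0$ on $\partial\Omega(t)$.
\end{itemize}
The kinematic boundary condition $Uh=0$ is then contained in \eqref{eq:potential}.

The starting point of \cite{LTX} is to use the enthalpy as the vertical coordinate. We do the same, but we also change the time and the horizontal position, in such a way that the flow is still described by a potential. Write $D$ for the space-time gradient, and set
\[
\mathbf x=(t,x,y),\qquad p=(p_0,v,w)=D\phi,\qquad G(p):=w\bigl(p_0+\tfrac12|v|^2+\tfrac16w^2\bigr).
\]
Define $\mathbf X=(T,X,Y):=\mathbf x-G'(p)$ and a new unknown $\psi(\mathbf X)$ by
\begin{equation}\label{eq:coordinates}
T=t-w,\qquad X=x-wv,\qquad Y=h,\qquad \psi:=\phi-p\cdot G'(p)+G(p).
\end{equation}
Then $d\psi=p\cdot d\mathbf x-p\cdot G''(p)\,dp=p\cdot d\mathbf X$. Wherever the map is invertible, it follows that
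\begin{equation}\label{eq:inverse}
D\psi=p,\qquad \mathbf x=\mathbf X+G'(D\psi),\qquad M:=\frac{\partial\mathbf x}{\partial\mathbf X}=I+G''(p)D^2\psi,\qquad D^2\phi=D^2\psi\,M^{-1}.
\end{equation}
The gas now fills the fixed half space $\mathbb H:=\R^2\times[0,\infty)$. With $J:=\det M$, the equation is $F(\psi):=JE(\phi)=0$. We call $\partial_T,\partial_{X_1},\partial_{X_2}$ \emph{tangential} derivatives, and denote any of them by $\partial_\mu$. The symbols $\nabla$, $\Delta$ and $\partial^\beta$ refer to all three space variables.

\begin{lemma}\label{lm:structure}
We have $F(\psi)=-\psi_{TT}-A\psi+\cN(\psi)$, where
\[
A:=-\tfrac1\alpha Y\Delta-\partial_Y,\qquad \cN=\sum_{r\ge2}\cN_r\quad\text{(a finite sum)}.
\]
Each $\cN_r$ is a linear combination of monomials
\begin{equation}\label{eq:monomial}
Y^d\prod_{l=1}^r\partial_T^{i_l}\partial^{\beta_l}\psi,\qquad d\in\{0,1\},\quad 1\le i_l+|\beta_l|\le2,\quad \sum_l|\beta_l|\ge 2d+r-1 .
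\end{equation}
If $d=0$, all second derivatives in \eqref{eq:monomial} are purely tangential. Moreover,
\begin{equation}\label{eq:quadratic}
\cN_2(\psi)=-2\nabla_X\psi\cdot\nabla_X\psi_T+\frac{2Y}{\alpha}\bigl(\psi_{TY}\Delta_X\psi-\nabla_X\psi_T\cdot\nabla_X\psi_Y\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathbf u=(1,v,w)$. Then $Uh=w-D^2\phi(\mathbf u,\mathbf u)$ and $F=JUh+\frac Y\alpha J\Delta\phi$. Since $JD^2\phi=D^2\psi\operatorname{adj}M$, both $JUh$ and $J\Delta\phi$ are polynomials in $\nabla\psi$ and $D^2\psi$.

Now $Uh=UY$ is the last component of $M^{-1}\mathbf u$. By Cramer's rule,
\[
JUh=\det(\partial_T\mathbf x,\partial_{X_1}\mathbf x,\partial_{X_2}\mathbf x,\mathbf u).
\]
The last column of $G''(p)$ is $\mathbf u$. Hence $\partial_\mu\psi_Y$ enters $\partial_\mu\mathbf x$ only through a multiple of $\mathbf u$, and it drops out of the determinant. This proves the claim for $d=0$.

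The scaling $\phi\mapsto s^{-3}\phi(st,s^2x,s^2y)$ commutes with \eqref{eq:coordinates}, and it replaces $F$ by $s^{-1}F(sT,s^2X,s^2Y)$. Thus every monomial satisfies $2d+\sum_l(3-i_l-2|\beta_l|)=1$. This gives the last inequality in \eqref{eq:monomial}.

Finally, up to terms of higher degree, $J=1+2\psi_{TY}$ and $(D^2\phi)_{ab}=\psi_{ab}-\psi_{aT}\psi_{bY}-\psi_{aY}\psi_{bT}$. So the linear part of $E$ is $E_1=\psi_Y-\psi_{TT}+\frac Y\alpha\Delta\psi$, and its quadratic part is
\[
E_2=2\psi_{TT}\psi_{TY}-2\nabla\psi\cdot\nabla\psi_T-\tfrac{2Y}\alpha\nabla\psi_T\cdot\nabla\psi_Y .
\]
Then $\cN_2=E_2+2\psi_{TY}E_1$, which is \eqref{eq:quadratic}.
\end{proof}

We are therefore led to the equation
\begin{equation}\label{eq:main}
\psi_{TT}+A\psi=\cN(\psi)\qquad\text{in }\mathbb H,
\end{equation}
with no boundary condition other than smoothness.

\begin{remark}
For purely vertical motions, \eqref{eq:coordinates} is the hodograph transformation of Carrier and Greenspan \cite{CG}, which makes the equation linear; see \cite{GP} for general $\gamma$. In three dimensions, \eqref{eq:main} is fully nonlinear. What we gain is that the symmetries of the problem become vector fields tangent to the boundary, and that variations of $\psi$ are automatically good unknowns in the sense of Alinhac \cite{Al}; see \eqref{eq:linearized}.
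\end{remark}

\begin{remark}
We use the vector field method of Klainerman \cite{Kl}, normal forms \cite{Sh}, and the method of space-time resonances \cite{GMS}. Our counting of weighted derivatives follows \cite{JM,IT}. Space-time resonant triads occur when $\kappa_n+\kappa_{n'}=\kappa_{n''}$, which is possible exactly when $\alpha$ is an even integer. Lemma \ref{lm:division} shows that their coefficients vanish. For $\alpha=1$, the modes \eqref{eq:dispersion} are those of edge waves on a plane beach. Triads of edge waves, including the degenerate case of collinear ones, were studied formally in \cite{KPO}.
\end{remark}

Section \ref{sec:prelim} contains the functional setting and the main theorems. Energy estimates are proved in section \ref{sec:apriori}, and normal derivatives are recovered in section \ref{sec:regularity}. In section \ref{sec:decay} we prove the sharp decay, which closes the \emph{a priori} estimates. The global solution is constructed in section \ref{sec:global}, and its asymptotic behavior is described in section \ref{sec:scattering}.

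\section{Preliminaries and main theorems}\label{sec:prelim}

\subsection{Notation and weighted inequalities}

We write $\norm{\cdot}$ for the norm of $L^2(\mathbb H,Y^{\alpha-1}dXdY)$ and $\norm{\cdot}_\infty$ for the supremum norm on $\mathbb H$. Norms on $\R^2$ are written $|\cdot|_{L^p}$. Implicit constants depend only on $\alpha$ and on the number of derivatives involved, unless stated otherwise. Let
\[
\sigma:=(1+Y)^{1/2}=(1+h)^{1/2},\qquad [f]_m:=\sum_{1\le i+|\beta|\le m}\sigma^{|\beta|}\,|\partial_T^i\partial^\beta f| .
\]
We define $[\phi]_m$ in the same way, with derivatives in $(t,x,y)$. Regarding $\cN_r$ as a symmetric multilinear form, we obtain from \eqref{eq:monomial} that
\begin{equation}\label{eq:counting}
|\cN_r(f_1,\dots,f_r)|\lesssim\sigma^{1-r}\,[f_1]_2\cdots[f_r]_2 .
\end{equation}

These weights are adapted to \eqref{eq:coordinates}. Fix a point, let $\sigma_0$ be the value of $\sigma$ there, and divide $x,y,X,Y,\phi,\psi$ by $\sigma_0$. In these \emph{rescaled variables}, $\sigma^{-1}[\cdot]_m$ is the unweighted sum of the derivatives of orders $1,\dots,m$ at the point. The transformation keeps its form, with $G$ replaced by $wp_0+\sigma_0^{-1}(\frac12w|v|^2+\frac16w^3)$, whose coefficients are bounded. The chain rule therefore gives, for $m\ge2$,
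\begin{equation}\label{eq:comparable}
\sigma^{-1}[\phi]_m\approx\sigma^{-1}[\psi]_m\quad\text{at corresponding points, if either side is small.}
\end{equation}
Likewise, let $\nabla_{\mathbf x}$ denote the gradient in $(x,y)$ at fixed $t$. If $\sigma^{-1}[\psi]_2$ is small, then $J\approx1$ and
\begin{equation}\label{eq:frames}
|Uf-f_T|+\sigma|\nabla_{\mathbf x}f-\nabla f|\lesssim\sigma^{-1}[\psi]_2\,[f]_1 .
\end{equation}

\bigskip

Next we diagonalize $A$; see \cite[Chapter V]{Sz} for the facts on the Laguerre polynomials $L_n^{s-1}$ used below. For $s>0$, the functions
\[
\ell_n^s(Y):=\Bigl(\frac{2^sn!}{\Gamma(n+s)}\Bigr)^{1/2}L_n^{s-1}(2Y)e^{-Y},\qquad n\ge0,
\]
form an orthonormal basis of $L^2(Y^{s-1}dY)$, and $(-Y\partial_Y^2-s\partial_Y+Y)\ell_n^s=(2n+s)\ell_n^s$. After a Fourier transform in $X$, the operator $A$ becomes $A_k=\frac Y\alpha(|k|^2-\partial_Y^2)-\partial_Y$. Its normalized eigenfunctions are
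\[
e_n(k,Y):=|k|^{\alpha/2}\ell_n^\alpha(|k|Y),\qquad A_ke_n=\omega_n(k)^2e_n .
\]
We expand $\hat f(k,Y)=\sum_nf_n(k)e_n(k,Y)$, and define $\Lambda=A^{1/2}$ by $(\Lambda f)_n=\omega_nf_n$.

An operator $P=Y^{b/2}\partial^\beta$, with $b$ an integer and $0\le b\le|\beta|$, is called \emph{admissible}. Its \emph{order} is $\ord P:=2|\beta|-b$.

\begin{lemma}\label{lm:elliptic}
For $f\in C_c^\infty(\mathbb H)$ and every integer $j\ge0$,
\[
\norm{\Lambda^jf}\approx\sum_{\ord P=j}\norm{Pf},
\]
where the sum is over admissible operators. The same holds in $L^2(Y^{\alpha-1}dY)$ for each fixed $k\ne0$ and for Schwartz functions of $Y\ge0$, uniformly in $k$.
\end{lemma}

\begin{proof}
By scaling, it suffices to take $|k|=1$. The operator $A^l$ is a combination of admissible operators of order $2l$, and $\alpha\norm{\Lambda f}^2=\norm{\sqrt Y\nabla f}^2$. This gives the inequality $\lesssim$.

For the converse, let $H^m_s$ be the space with norm $(\sum_n(n+1)^m|c_n|^2)^{1/2}$, where $c_n$ are the coefficients in the basis $\ell_n^s$. The identities $(L_n^{s-1})'=-L_{n-1}^s$ and $L_n^{s-1}=L_n^s-L_{n-1}^s$ give
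\[
(\partial_Y+1)\ell_n^s=-\sqrt{2n}\,\ell_{n-1}^{s+1},\qquad(\partial_Y-1)\ell_n^s=-\sqrt{2(n+s)}\,\ell_n^{s+1}.
\]
Hence both $\partial_Y$ and the identity map $H_s^{m+1}$ to $H_{s+1}^m$.

Next, $L_{n-1}^s=\sum_{i<n}L_i^{s-1}$ gives $(\partial_Y+1)\ell_n^s=\sum_{i<n}O\bigl((\frac{i+1}{n+1})^{(s-1)/2}\bigr)\ell_i^s$. For $m\ge0$, the matrix
\[
\frac1{n+1}\Bigl(\frac{i+1}{n+1}\Bigr)^{(s+m-1)/2}\mathbf 1_{i<n}
\]
is bounded on $\ell^2$, by Schur's test with the weight $(n+1)^{-1/2}$. Hence both $\partial_Y$ and the identity map $H_s^{m+2}$ to $H_s^m$.

Apply the second property $|\beta|-b$ times, and then the first one $b$ times. This shows that $\partial^\beta$ maps $H_\alpha^{2|\beta|-b}$ to $H^0_{\alpha+b}$, as required.
\end{proof}

The bound $\norm{Pf}\lesssim\norm{\Lambda^{\ord P}f}$ was proved for arbitrary expansions, so it also applies to spectral truncations of $f$.

\subsection{Energy and decay functionals}

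Translations, rotations and scaling are generated by
\[
\Gamma\in\{\partial_T,\ \partial_{X_1},\ \partial_{X_2},\ \Theta,\ S\},\qquad\Theta:=X_1\partial_{X_2}-X_2\partial_{X_1},\qquad S:=T\partial_T+S_0-3,
\]
where $S_0:=2(X\cdot\nabla_X+Y\partial_Y)$. Put $\tilde S=S+2$, and $\tilde\Gamma=\Gamma$ for the other fields. The invariance of $F$ means that $(\partial_T^2+A)\Gamma=\tilde\Gamma(\partial_T^2+A)$ and
\begin{equation}\label{eq:leibniz}
\tilde\Gamma\cN_r(f_1,\dots,f_r)=\sum_l\cN_r(f_1,\dots,\Gamma f_l,\dots,f_r).
\end{equation}
For a word $a$ of length $|a|$ in these fields, set
\[
\psi^a:=\Gamma^a\psi,\qquad\cN^a:=\tilde\Gamma^a\cN(\psi),\qquad V^a:=(\partial_T+i\Lambda)\psi^a,\qquad f^a:=e^{-iT\Lambda}V^a .
\]
For solutions of \eqref{eq:main},
\begin{equation}\label{eq:profile}
(\partial_T^2+A)\psi^a=\cN^a,\qquad\partial_Tf^a=e^{-iT\Lambda}\cN^a .
\end{equation}

With $P$ ranging over the admissible operators of positive order, define
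\[
\dbl\psi_m:=\sum_{|a|\le m-1}|\partial_T\psi^a|+\sum_{|a|+\ord P\le m}|P\psi^a| .
\]
From the definitions and Lemma \ref{lm:elliptic}, we have
\begin{gather}
[\psi^a]_j\lesssim\dbl\psi_{|a|+2j}\ \text{ everywhere},\qquad[\psi^a]_j\lesssim\dbl\psi_{|a|+j}\ \text{ for }Y\ge1,\label{eq:brackets}\\
\norm{\dbl\psi_m}\approx\sum_{|a|+j\le m-1}\norm{\Lambda^jf^a}.\label{eq:equivalence}
\end{gather}

Fix an integer $M_0\ge\alpha+4$, and put $N_0:=M_0+5$. Let $K_2$ be the integer given by Proposition \ref{prop:local} for $m=2$; it depends only on $\alpha$. Fix an even integer $N$, and then $N_1,N_2$, by
\begin{equation}\label{eq:indices}
N\ge\max\{4N_0+16,\,4K_2\},\qquad N_1:=\tfrac N2+4,\qquad N_2:=N_1+N_0 .
\end{equation}
With $\ang f:=|Uf|+\sqrt Y|\nabla f|$, the energy and decay functionals are
\[
\cE(T):=\sum_{|a|\le N}\norm{\ang{\psi^a}}^2,\qquad\cD(T):=\norm{\sigma^{-1}\dbl\psi_{N_1}}_\infty .
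\]

\subsection{Main theorems}

\begin{theorem}[Global Existence and Asymptotic Stability]\label{thm:global}
Let $\gamma>1$ and $r_0>0$. There are an integer $K$ and constants $\eps_0,C>0$ with the following property. Let $q_0,\phi_0\in C^\infty(\R^3)$ be supported in the ball of radius $r_0$ about the origin, and suppose that
\[
\eps:=\norm{q_0}_{C^K}+\norm{\nabla\phi_0}_{C^K}\le\eps_0 .
\]
Then there is a unique smooth flow, defined for all $t\ge0$, with
\[
\Omega(0)=\{y+q_0>0\},\qquad h|_{t=0}=y+q_0,\qquad\phi|_{t=0}=\phi_0 .
\]
For all $t\ge0$, it satisfies
\begin{equation}\label{eq:decay}
|\zeta(t)|_{W^{1,\infty}}+\sup_{\Omega(t)}\Bigl(|u|+\sqrt{1+h}\,|\nabla u|+\frac{|h-y|}{\sqrt{1+h}}+|\nabla(h-y)|\Bigr)\le\frac{C\eps}{1+t}.
\end{equation}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:global}]
Uniqueness follows from Lemma \ref{lm:dependence}. Existence and \eqref{eq:decay} are proved in Proposition \ref{prop:global}, using the estimates of Proposition \ref{prop:apriori}.
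\end{proof}

\begin{theorem}[Scattering and Sharpness]\label{thm:scattering}
In Theorem \ref{thm:global}, let $\eps_0$ be small enough. Then \eqref{eq:coordinates} defines a smooth solution $\psi$ of \eqref{eq:main} for all $T\ge0$. There are $\theta'=\theta'(\gamma)>0$ and a finite energy solution $\psi_\infty$ of $(\partial_T^2+A)\psi_\infty=0$ such that
\[
\norm{\partial_T(\psi-\psi_\infty)}+\norm{\sqrt Y\nabla(\psi-\psi_\infty)}\le C\eps(1+T)^{-\theta'} .
\]
Unless the flow is the equilibrium, $\limsup_{t\to\infty}t\,|\zeta(t)|_{L^\infty}>0$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:scattering}]
Combine Propositions \ref{prop:global} and \ref{prop:scattering}.
\end{proof}

\begin{remark}
An unbounded domain is necessary. In the periodic layer of \cite{LTX}, smooth inviscid flows conserve their energy relative to the equilibrium, so no other solution can converge to it uniformly. We do not treat an unbounded layer above a solid ground, where the scaling symmetry is lost, nor flows with vorticity.
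\end{remark}

\section{\emph{A priori} estimates}\label{sec:apriori}

This section and the next two are devoted to the following proposition.

\begin{proposition}\label{prop:apriori}
Let $\psi\in C^\infty([0,T^*]\times\mathbb H)$ be a compactly supported solution of \eqref{eq:main}, with $\cE(0)^{1/2}+\cD(0)\le\eps$. If $\eps$ is small enough, then on $[0,T^*]$,
\[
\cD(T)\le\frac{C\eps}{1+T},\qquad\cE(T)^{1/2}\le C\eps(1+T)^{C\eps}.
\]
Neither $C$ nor the smallness condition depends on $T^*$.
\end{proposition}

We argue by continuity. Until the end of section \ref{sec:decay}, we assume that
\begin{equation}\label{eq:bootstrap}
\cD(T)\le\frac{\eps_1}{1+T},
\end{equation}
where $\eps_1\ge\eps$ is a small constant to be chosen. Implicit constants do not depend on $\eps_1$. By \eqref{eq:bootstrap}, the map $\mathbf X\mapsto\mathbf x$ is locally invertible, which is all that we need here.

\subsection{Basic energy}

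\begin{proposition}\label{prop:basic}
There is a functional $I[f](T)\approx\norm{\ang f}^2$ such that, for smooth compactly supported $f$,
\[
\Bigl|\frac d{dT}I[f]\Bigr|\lesssim\cD\,I[f]+\norm{F'(\psi)f}\,I[f]^{1/2}.
\]
\end{proposition}

\begin{proof}
Vary $\psi$ in the direction $f$ in the identity $\phi(\mathbf X+G'(p))=\psi+p\cdot G'(p)-G(p)$. The term $p\cdot G''(p)Df$ appears on both sides, so the variation of $\phi$ at fixed $\mathbf x$ is $f$. The variation of $h$ at fixed $\mathbf x$ is then $-Uf$. Since $E(\phi)\equiv0$, we find
\begin{equation}\label{eq:linearized}
F'(\psi)f=-J\mathcal Lf,\qquad\mathcal Lf:=U^2f+\tfrac1\alpha\Delta\phi\,Uf-\tfrac1\alpha h^{1-\alpha}\,\mathrm{div}_{\mathbf x}(h^\alpha\nabla_{\mathbf x}f).
\end{equation}
Let $\mathfrak e=\frac12h^{\alpha-1}\bigl((Uf)^2+\frac h\alpha|\nabla_{\mathbf x}f|^2\bigr)$. Using $Uh=-\frac1\alpha h\Delta\phi$, we compute
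\[
\partial_t\mathfrak e+\mathrm{div}_{\mathbf x}\Bigl(\mathfrak eu-\frac{h^\alpha}\alpha Uf\,\nabla_{\mathbf x}f\Bigr)=h^{\alpha-1}Uf\,\mathcal Lf-\frac{h^{\alpha-1}}{2\alpha}\Delta\phi\,(Uf)^2-\frac{h^\alpha}\alpha\nabla^2\phi(\nabla_{\mathbf x}f,\nabla_{\mathbf x}f).
\]
After multiplication by $J$, the left-hand side is a divergence in $\mathbf X$. The $Y$-component of the current is $J(\mathfrak e\,Uh-\frac1\alpha h^\alpha Uf\,\nabla_{\mathbf x}f\cdot\nabla_{\mathbf x}h)=O(Y^\alpha)$, so there is no flux through $Y=0$. The $T$-component is
\[
J\bigl(\mathfrak e\,(1-Uw)+\tfrac1\alpha h^\alpha Uf\,\nabla_{\mathbf x}f\cdot\nabla_{\mathbf x}w\bigr),
\]
and we let $I[f]$ be its integral over $\mathbb H$.

By \eqref{eq:comparable}, $|Uw|+\sigma|\nabla^2\phi|\lesssim\cD$. By \eqref{eq:frames},
\begin{equation}\label{eq:fT}
|f_T|\lesssim|Uf|+\sigma|\nabla f|,\qquad\text{and so}\qquad\sqrt Y\sigma^{-1}[f]_1\lesssim\ang f .
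\end{equation}
Using \eqref{eq:frames} again, we get $\mathfrak e\approx Y^{\alpha-1}\ang f^2$. The proposition follows by integration.
\end{proof}

\subsection{The tangential derivative estimates}

At the top order, the energy controls $U\psi^a$ without the weight $\sqrt Y$, but it does not control $\nabla_X\psi^a$ in this way. We must show that the commutators respect this. Define
\[
\{f\}:=\ang f+\sum_\mu\ang{\partial_\mu f}+|\nabla f|+Y|\nabla^2f| .
\]
By \eqref{eq:fT},
\begin{equation}\label{eq:curly}
[f]_2\lesssim\{f\}\ \text{ for }Y\ge1,\qquad|Df|+Y|D^2f|+\sum_\mu|U\partial_\mu f|\lesssim\{f\}\ \text{ for }Y\le1 .
\end{equation}

\begin{lemma}\label{lm:good}
Let $\cK$ be one of the operators
\[
\cK_0:=F'(\psi)+A+U\partial_T,\qquad\cK_\Gamma:=F''(\psi)(\Gamma\psi,\cdot\,).
\]
Then $|\cK f|\lesssim\cD\{f\}$.
\end{lemma}

\begin{proof}
We have $\cK_0=\cN'(\psi)+(U-\partial_T)\partial_T$ and $\cK_\Gamma=\cN''(\psi)(\Gamma\psi,\cdot)$. For $Y\ge1$, the claim follows from \eqref{eq:counting}, \eqref{eq:frames} and \eqref{eq:curly}. For $Y\le1$, these formulas show that $\cK$ has no term of order zero, and that its coefficients and their $Y$-derivatives are $O(\cD)$.

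We claim that on $Y=0$ the principal symbol of $\cK$ has the form $(U\cdot\xi)(B\cdot\xi)$, for some tangential vector $B$. Note that $U$ is tangent to $Y=0$, since $UY=-\frac1\alpha Y\Delta\phi$. By \eqref{eq:linearized}, the principal symbol of $F'(\psi)$ is $-J(U\cdot\xi)^2$, plus $Y$ times a smooth quadratic form. This proves the claim for $\cK_0$, with $B=\partial_T-JU$.

By \eqref{eq:leibniz}, $\cK_\Gamma=\tilde\Gamma F'(\psi)-F'(\psi)\Gamma$. Let $Z$ be the vector field part of $\Gamma$, so that $ZY\in\{0,2Y\}$. The principal symbol of $\cK_\Gamma$ is the Lie derivative along $Z$ of that of $F'(\psi)$, plus a constant multiple of the latter. The claim follows, with $B$ a combination of $U$ and $[Z,U]$.

The $T$-component of $U$ is close to $1$, so $|B|\lesssim\cD$. Freezing the coefficients at $Y=0$, we obtain, for $Y\le1$,
\[
|\cK f|\lesssim\cD\Bigl(\sum_\mu|U\partial_\mu f|+Y|D^2f|+|Df|\Bigr)\lesssim\cD\{f\}.\qedhere
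\]
\end{proof}

\begin{proposition}\label{prop:energy}
Let $\mathcal X:=\sum_{|a|\le N-1}\norm{\{\psi^a\}}$. There is a constant $C_0$ such that
\[
\mathcal X\lesssim\cE^{1/2}\lesssim\eps(1+T)^\delta,\qquad\delta:=C_0\eps_1 .
\]
\end{proposition}

\begin{proof}
We first show that
\begin{equation}\label{eq:commutator}
\norm{F'(\psi)\psi^a}\lesssim\cD\mathcal X\qquad\text{for }|a|\le N .
\end{equation}
Let $|a|\ge1$, and apply $\tilde\Gamma^a$ to $F(\psi)=0$. By \eqref{eq:leibniz},
\[
F'(\psi)\psi^a=-\sum F^{(r)}(\psi)(\psi^{a_1},\dots,\psi^{a_r}),
\]
where the sum is over the partitions of $a$ into $r\ge2$ nonempty subwords. Let $a_1$ be the longest one. The others have length at most $N/2$, so they satisfy $\sigma^{-1}[\psi^{a_l}]_2\lesssim\cD$.

If $|a_1|=N-1$, the term is $\cK_\Gamma\psi^{a_1}$, and Lemma \ref{lm:good} applies. If $|a_1|\le N-2$, then Lemma \ref{lm:structure}, \eqref{eq:counting} and \eqref{eq:curly} bound the term by $C\cD(\{\psi^{a_1}\}+\sum_\mu\{\partial_\mu\psi^{a_1}\})$. Here we use that a second derivative which is not multiplied by $Y$ is tangential. The same bound applies to $F'(\psi)\psi=\sum_r(r-1)\cN_r(\psi)$. This proves \eqref{eq:commutator}.

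Next, Lemma \ref{lm:elliptic} gives $\norm{\nabla f}+\norm{Y\nabla^2f}\lesssim\norm{Af}$. Since $A=\cK_0-F'(\psi)-U\partial_T$,
\[
\mathcal X\lesssim\cE^{1/2}+\sum_{|a|\le N-1}\norm{A\psi^a}\lesssim\cE^{1/2}+\cD\mathcal X .
\]
Hence $\mathcal X\lesssim\cE^{1/2}$. By Proposition \ref{prop:basic} and \eqref{eq:commutator}, the sum $\mathcal I=\sum_{|a|\le N}I[\psi^a]\approx\cE$ satisfies $\mathcal I'\lesssim\cD\mathcal I$. We conclude by \eqref{eq:bootstrap} and Gr\"onwall's inequality.
\end{proof}

\section{Normal regularity at the vacuum boundary}\label{sec:regularity}

We now use the equation to exchange time derivatives for powers of $\Lambda$.

\begin{lemma}\label{lm:product}
Let $|a|+j\le m\le N-2$. Then
\[
\norm{\Lambda^j\tilde\Gamma^a\cN_r(\psi)}\lesssim\cD^{r-1}\norm{\dbl\psi_{m+3}} .
\]
If $j\ge1$, then $m+3$ can be replaced by $m+2$.
\end{lemma}

\begin{proof}
By Lemma \ref{lm:elliptic} and \eqref{eq:leibniz}, it suffices to bound $P(Y^dg_1\cdots g_r)$ pointwise. Here $P$ is admissible of order $j$, $g_l=\partial_T^{i_l}\partial^{\beta_l}\psi^{a_l}$ is as in \eqref{eq:monomial}, and $\sum|a_l|=|a|$.

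For $Y\ge1$, the Leibniz rule and \eqref{eq:monomial} bound this by a sum of terms
\[
\sigma^{1-r}\prod_l[\psi^{a_l}]_{j_l+2},\qquad\sum_lj_l\le j .
\]
All factors but one have $|a_l|+j_l\le m/2$, and \eqref{eq:brackets} gives the bound $\cD^{r-1}\dbl\psi_{m+2}$.

Let $Y\le1$. In the Leibniz rule, we attach each factor $Y^{1/2}$ of $P$ to a different derivative. This produces terms
\[
\prod_lP_lg_l\quad(d=0),\qquad Y^{1-j'/2}\prod_lP_lg_l\quad(d=1,\ j'\in\{0,1,2\}).
\]
Here the $P_l$ are admissible and $\sum\ord P_l=j-j'$, with $j'=0$ if $d=0$. Suppose that $m_l:=|a_l|+\ord P_l$ is largest for $l=1$. For $l\ge2$, we have $|P_lg_l|\lesssim\dbl\psi_{m/2+4}\lesssim\cD$. It remains to bound the first factor.

If $i_1+|\beta_1|=1$, it is bounded by $\dbl\psi_{m_1+2}$. Let $i_1+|\beta_1|=2$. If $d=1$, we include the power of $Y$, and get
\[
Y^{1-j'/2}|P_1g_1|\lesssim\dbl\psi_{m_1+2+j'}\le\dbl\psi_{m+2}.
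\]
If $d=0$, the two derivatives in $g_1$ are tangential. When $\ord P_1\ge1$, we count both of them as vector fields and get $\dbl\psi_{m_1+2}$. When $P_1$ is the identity, we count one of them as a vector field and get $\dbl\psi_{|a|+3}$. Since $|a|+3\le m+2$ for $j\ge1$, the lemma follows.
\end{proof}

\begin{proposition}\label{prop:regularity}
We have $\norm{\dbl\psi_N}\lesssim\eps(1+T)^\delta$.
\end{proposition}

\begin{proof}
The norms $\norm{\partial_T\psi^a}$, $\norm{\Lambda\psi^a}$ and $\norm{\Lambda^2\psi^a}$ with $|a|\le N-1$ are bounded by $C\mathcal X$. For $j\ge3$ and $|a|+j\le N$, \eqref{eq:profile} and Lemma \ref{lm:product} give
\[
\norm{\Lambda^j\psi^a}\le\norm{\Lambda^{j-2}\partial_T^2\psi^a}+C\cD\norm{\dbl\psi_N}.
\]
By induction on $j$ and Lemma \ref{lm:elliptic}, $\norm{\dbl\psi_N}\lesssim\mathcal X+\cD\norm{\dbl\psi_N}$. We absorb the last term and apply Proposition \ref{prop:energy}.
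\end{proof}

\section{Decay estimates}\label{sec:decay}

\subsection{Linear dispersion}

The first lemma is a variant of the dispersive estimate for water waves in \cite{GMS}. Below, $\partial_\vartheta$ is the angular derivative in $k$.

\begin{lemma}\label{lm:2d}
Let $\hat g$ be supported in $\{k_0/4\le|k|\le4k_0\}\subset\R^2$. Then, for $s\ge0$,
\[
\bigl|e^{is|D_X|^{1/2}}g\bigr|_{L^\infty}\lesssim\frac{k_0}{1+s\sqrt{k_0}}\sum_{i\le1,\,j\le3}\bigl|(k\cdot\nabla_k)^i\partial_\vartheta^j\hat g\bigr|_{L^2}.
\]
\end{lemma}

\begin{proof}
We may take $k_0=1$ and $s\ge1$. In polar coordinates, the phase is $r|X|\cos\vartheta+s\sqrt r$. If $|X|\le s/8$, its radial derivative is at least $s/8$, and we integrate by parts once in $r$. If $|X|\ge s/8$, stationary phase in $\vartheta$ gives
\[
\int e^{ir|X|\cos\vartheta}\hat g\,d\vartheta=\sum_\pm c_\pm\frac{e^{\pm ir|X|}}{\sqrt{r|X|}}\,\hat g(r,\vartheta_\pm)+O\bigl(|X|^{-1}\norm{\hat g(r,\cdot)}_{C^2}\bigr),\qquad\vartheta_+=0,\ \vartheta_-=\pi .
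\]
The phases $\pm r|X|+s\sqrt r$ have second derivatives of size $s$. By van der Corput's lemma \cite[Chapter VIII]{St}, the radial integrals of the main terms are $O\bigl((s|X|)^{-1/2}\norm{\hat g(\cdot,\vartheta_\pm)}_{W^{1,1}}\bigr)$. The Sobolev inequality on the circle finishes the proof.
\end{proof}

To sum over the modes, we need bounds on the eigenfunctions. Let $\nu:=\max\{\frac12-\alpha,0\}$ and $c_0:=\frac12-\nu>0$.

\begin{lemma}\label{lm:eigen}
Let $b,i,j\ge0$ be integers with $b\le i+j$. Put $\lambda=\omega_n(k)$ and $\mathfrak p=\lambda^{b-2i-2j}Y^{b/2}|k|^i\partial_Y^je_n(k,Y)$. Then
\[
|\mathfrak p|+|k\cdot\nabla_k\mathfrak p|\lesssim(n+1)^\nu\lambda^\alpha\bigl(1+\lambda\sqrt Y\bigr).
\]
\end{lemma}

\begin{proof}
We have $\mathfrak p(s^2k,s^{-2}Y)=s^\alpha\mathfrak p(k,Y)$. So we may assume that $\lambda=1$, that is, $|k|=1/\kappa_n\le1$. The same identity gives
\[
k\cdot\nabla_k\mathfrak p=\bigl(\tfrac\alpha2+Y\partial_Y\bigr)\mathfrak p=\tfrac{\alpha+b}2\mathfrak p+\sqrt Y\,\mathfrak p_1,
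\]
where $\mathfrak p_1$ is of the same type as $\mathfrak p$. It thus suffices to prove $|\mathfrak p|\lesssim|k|^{-\nu}$. By Lemma \ref{lm:elliptic}, all functions of this type are $O(1)$ in $L^2(Y^{\alpha-1}dY)$.

For $Y\le1$, the Sobolev inequality on $[Y/2,Y]$ gives $|\partial_Y^je_n|\lesssim Y^{-\alpha/2}$ for every $j$. Repeated integration from $Y=1$ removes the singularity, so $|\mathfrak p|\lesssim1$.

For $Y\ge1$, the Sobolev inequality in the variable $\sqrt Y$ gives
\[
|\mathfrak p|^2\lesssim\int_1^\infty\bigl(|\mathfrak p|^2+|\mathfrak p_1|^2\bigr)Y^{-1/2}\,dY .
\]
Here $Y^{-1/2}\le Y^{\alpha-1}|k|^{-2\nu}(1+Y|k|^2)$. Multiplication by $\sqrt Y|k|$ preserves the type, so the integral is $O(|k|^{-2\nu})$.
\end{proof}

Fix $\chi\in C_c^\infty(\frac12,2)$ with $\chi\ge0$ and $\sum_{l\in\mathbb Z}\chi(2^{-l}\cdot)=1$ on $(0,\infty)$. Let $\Pi_{n,l}$ be the operator that keeps only the coefficient $f_n$ and multiplies it by $\chi(2^{-l}\omega_n)$. The \emph{size} of $(n,l)$ is $\max\{n+1,2^{|l|}\}$. We write $\Pi_{\le R}$ and $\Pi_{>R}$ for the sums of the $\Pi_{n,l}$ of size at most $R$ and greater than $R$. Note that $\Pi_{>1/2}$ is the identity. We have
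\begin{equation}\label{eq:action}
(\Theta f)_n=\partial_\vartheta f_n,\qquad(S_0f)_n=-(2k\cdot\nabla_k+4+\alpha)f_n,
\end{equation}
and we define $\tnorm f:=\sum_{i\le1,\,j\le3}\norm{(1+\Lambda)^{M_0}S_0^i\Theta^jf}$.

\begin{proposition}\label{prop:dispersive}
Let $P$ be admissible of order $j\ge0$. For $R\ge\frac12$ and $T\ge0$,
\[
\norm{\sigma^{-1}P\Lambda^{-j}e^{iT\Lambda}\Pi_{>R}f}_\infty\lesssim\frac{R^{-c_0}}{1+T}\tnorm f .
\]
\end{proposition}

\begin{proof}
Let $\lambda=2^l$. Let $a_{n,l}$ be the sum of the $L^2$ norms of $(k\cdot\nabla_k)^i\partial_\vartheta^{j'}f_n$, for $i\le1$ and $j'\le3$, on $\{\lambda/2\le\omega_n\le2\lambda\}$. For fixed $Y$, apply Lemma \ref{lm:2d} with $k_0=\lambda^2/\kappa_n$ and $s=T\sqrt{\kappa_n}$. Together with Lemma \ref{lm:eigen}, this gives
\begin{align*}
\sigma^{-1}\bigl|P\Lambda^{-j}e^{iT\Lambda}\Pi_{n,l}f\bigr|&\lesssim\frac{\lambda^2}{(n+1)(1+\lambda T)}\,(n+1)^\nu\lambda^\alpha(1+\lambda)\,a_{n,l}\\
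&\lesssim\frac{(n+1)^{\nu-1}2^{-|l|}}{1+T}\,(1+\lambda)^{M_0}a_{n,l}.
\end{align*}
Now sum over the pairs of size greater than $R$, using the Cauchy--Schwarz inequality and \eqref{eq:action}.
\end{proof}

Set $\mathcal Y_m:=\sum_{|a|+j\le m-1}\tnorm{\Lambda^jf^a}$. Since $\partial_T\psi^a=\operatorname{Re}V^a$ and $\Lambda\psi^a=\operatorname{Im}V^a$, Proposition \ref{prop:dispersive} yields
\begin{equation}\label{eq:decay-Y}
\cD\lesssim\frac{\mathcal Y_{N_1}}{1+T},\qquad\norm{\sigma^{-1}[\Pi_{>R}\psi^a]_2}_\infty\lesssim\frac{R^{-c_0}\,\mathcal Y_{|a|+4}}{1+T}.
\end{equation}
By \eqref{eq:action}, $T\partial_T+S_0$ commutes with $e^{-iT\Lambda}$, and $(\partial_T+i\Lambda)S=(S+1)(\partial_T+i\Lambda)$. Hence
\[
\Theta f^a=f^{\Theta a},\qquad S_0f^a=f^{Sa}+2f^a-Te^{-iT\Lambda}\cN^a .
\]
We now use \eqref{eq:equivalence}, Lemma \ref{lm:product}, and the bound $T\cD\le1$. They give
\begin{equation}\label{eq:Y}
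\mathcal Y_m\lesssim\norm{\dbl\psi_{m+N_0}}\qquad\text{for }m+N_0\le N .
\end{equation}
Together with Proposition \ref{prop:regularity}, this shows that $\cD\lesssim\eps(1+T)^{\delta-1}$. To remove the loss $\delta$, we will prove that $\norm{\dbl\psi_{N_2}}$ stays bounded.

\subsection{The quadratic interactions}

Fix $R\ge1$. We call a quantity \emph{moderate} if it is bounded by $CR^C$, where $C$ depends only on $\alpha$ and on the derivatives and seminorms involved.

For $j=1,2$, fix a pair $(n_j,l_j)$ of size at most $R$ and a sign $\iota_j$. For $\eta_j\in\R^2\setminus\{0\}$, set
\[
\tau_j=\iota_j\omega_{n_j}(\eta_j),\qquad\xi_j=\nabla_{\eta_j}\tau_j,\qquad\tau=\tau_1+\tau_2,\qquad k=\eta_1+\eta_2 .
\]
Let $\varphi_j=e_{n_j}(\eta_j,Y)$. By \eqref{eq:quadratic}, the form $\cN_2$ maps the two waves $e^{i(\tau_jT+\eta_j\cdot X)}\varphi_j$ to $e^{i(\tau T+k\cdot X)}\mathfrak q$, where
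\begin{equation}\label{eq:symbol}
\mathfrak q(\eta_1,\eta_2,Y)=i\tau\,(\eta_1\cdot\eta_2)\,\varphi_1\varphi_2+\frac{iY}\alpha(\tau_2\eta_1-\tau_1\eta_2)\cdot\bigl(\eta_2\,\varphi_2\partial_Y\varphi_1-\eta_1\,\varphi_1\partial_Y\varphi_2\bigr).
\end{equation}
Let $\Sigma_c$ be the set where $c^{-1}\le2^{-l_j}\omega_{n_j}(\eta_j)\le c$ for $j=1,2$.

\begin{lemma}\label{lm:division}
There are smooth functions $\mathfrak m$ and $\mathfrak r$ of $(\eta_1,\eta_2,Y)$, supported in $(\eta_1,\eta_2)\in\Sigma_4$, such that
\begin{equation}\label{eq:division}
\mathfrak q=(A_k-\tau^2)\mathfrak m+(\xi_1-\xi_2)\cdot\mathfrak r\qquad\text{on }\Sigma_2 .
\end{equation}
All $\eta$-derivatives of $\mathfrak m$, $A_k\mathfrak m$ and $\mathfrak r$ are moderate in $L^2(Y^{\alpha-1}dY)$.
\end{lemma}

\begin{proof}
The map $\eta_j\mapsto\xi_j$ is a diffeomorphism of $\R^2\setminus\{0\}$. On $\Sigma_4$, it and its inverse have moderate derivatives. So we can use $(\xi_1,\xi_2)$ as variables.

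\emph{Step 1: the diagonal.} Let $\xi_1=\xi_2=\xi$, and put $s=1/(2|\xi|)$. Then
\[
(\tau_j,\eta_j)=\iota_j\kappa_{n_j}\Bigl(s,\ s^2\frac\xi{|\xi|}\Bigr),\qquad\tau=\kappa s,\qquad|k|=|\kappa|s^2,\qquad\text{where }\kappa:=\iota_1\kappa_{n_1}+\iota_2\kappa_{n_2}.
\]
In particular $\tau_2\eta_1=\tau_1\eta_2$, and therefore
\[
\mathfrak q=i\kappa s\,(\eta_1\cdot\eta_2)\,\varphi_1\varphi_2 .
\]
We claim that the equation $(A_k-\tau^2)\mathfrak m_0=\mathfrak q$ has a solution $\mathfrak m_0(\xi,Y)$. If $\kappa=0$, then $\mathfrak q=0$ and we take $\mathfrak m_0=0$.

Let $\kappa\ne0$. The eigenvalues of $A_k-\tau^2$ are $s^2|\kappa|(\kappa_n-|\kappa|)$. Both $|\kappa|$ and $\kappa_n-|\kappa|$ belong to the set $\{-3,\dots,3\}+\frac2\alpha\mathbb Z$, which has no accumulation point. So the nonzero eigenvalues have modulus $\gtrsim s^2$.

A zero eigenvalue occurs only if $|\kappa|=\kappa_{n_3}$ for some $n_3$. In that case, we can list $n_1,n_2,n_3$ in some order as $n,n',n''$, so that
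\[
\kappa_n+\kappa_{n'}=\kappa_{n''},\qquad\text{that is,}\qquad n''=n+n'+\frac\alpha2>n+n' .
\]
The three wave numbers are $s^2\kappa_n$, $s^2\kappa_{n'}$ and $s^2\kappa_{n''}$. Hence the inner product of $\mathfrak q$ with $e_{n_3}(k,\cdot)$ is a multiple of
\[
\int_0^\infty L_n^{\alpha-1}(2\kappa_nY)\,L_{n'}^{\alpha-1}(2\kappa_{n'}Y)\,L_{n''}^{\alpha-1}(2\kappa_{n''}Y)\,e^{-2\kappa_{n''}Y}\,Y^{\alpha-1}\,dY .
\]
With respect to the weight in this integral, the third polynomial is orthogonal to all polynomials of degree less than $n''$. The product of the first two has degree $n+n'<n''$. So the integral vanishes. This proves the claim, and we take $\mathfrak m_0$ orthogonal to the kernel.

\emph{Step 2: bounds.} By Lemma \ref{lm:elliptic} with $|k|=1$ and the Sobolev inequality, each Schwartz seminorm on $[0,\infty)$ is bounded by some $H_\alpha^m$ norm. Conversely, each $H_\alpha^m$ norm is bounded by finitely many Schwartz seminorms. For $s=1$, the numbers $|\eta_1|,|\eta_2|,|k|$ and their inverses are moderate when $\kappa\neq0$. Hence all Schwartz seminorms of $\mathfrak q$, and then of $\mathfrak m_0$, are moderate. For general $s$, the function $\mathfrak m_0$ is obtained from this one by the dilation $Y\mapsto s^2Y$ and multiplication by a fixed power of $s$. So $\mathfrak m_0$ is smooth in $\xi$, and its derivatives have moderate Schwartz seminorms in the relevant range of $\xi$.

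\emph{Step 3: off the diagonal.} Let $\tilde\chi$ be a cutoff supported in $\Sigma_4$, equal to $1$ on $\Sigma_2$, with moderate derivatives. Set
\[
\mathfrak m:=\tilde\chi\,\mathfrak m_0(\xi_1,Y),\qquad\mathfrak s:=\tilde\chi\,\mathfrak q-(A_k-\tau^2)\mathfrak m .
\]
Since $A_k$ is polynomial in $k$, the function $\mathfrak s$ is smooth even where $k=0$. Extend it by zero to all $(\xi_1,\xi_2)\in\R^4$. It has moderate derivatives, and it vanishes for $\xi_1=\xi_2$. Hence \eqref{eq:division} holds with
\[
\mathfrak r:=\tilde\chi\int_0^1(\nabla_{\xi_1}\mathfrak s)\bigl(\xi_2+z(\xi_1-\xi_2),\,\xi_2,\,Y\bigr)\,dz .\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:cauchy}
There is $\theta=\theta(\alpha)>0$ such that, for $|a|\le N_2-1$ and $1\le T_1\le T_2\le2T_1$,
\[
\norm{f^a(T_2)-f^a(T_1)}\lesssim\eps\,T_1^{2\delta-\theta}.
\]
\end{proposition}

\begin{proof}
By \eqref{eq:profile}, we must estimate $\int_{T_1}^{T_2}e^{-iT\Lambda}\cN^a\,dT$. By \eqref{eq:indices}, $N_2+3+N_0\le N$. So \eqref{eq:Y} and Proposition \ref{prop:regularity} give $\mathcal Y_{N_2+3}\lesssim\eps T^\delta$.

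\emph{Step 1: truncation.} By Lemma \ref{lm:product}, the terms of degree at least three in $\cN^a$ have norm $O(\eps T^{\delta-2})$. The remaining terms have the form $\cN_2(\psi^{a_1},\psi^{a_2})$, with $|a_1|+|a_2|=|a|$. We split such a term as
\[
\cN_2(\Pi_{>R}\psi^{a_1},\psi^{a_2})+\cN_2(\Pi_{\le R}\psi^{a_1},\Pi_{>R}\psi^{a_2})+\cN_2(\Pi_{\le R}\psi^{a_1},\Pi_{\le R}\psi^{a_2}).
\]
For the first two pieces we use \eqref{eq:counting}. The factor containing $\Pi_{>R}$ is estimated by \eqref{eq:decay-Y}. The other factor is estimated in $L^2$ by Lemma \ref{lm:elliptic}, since $\Pi_{\le R}$ is a contraction that commutes with $\Lambda$ and $\partial_T$. These two pieces have norm $O(\eps^2R^{-c_0}T^{2\delta-1})$.

\emph{Step 2: decomposition into modes.} Let $V^+=V^{a_j}$ and $V^-=\overline{V^{a_j}}$. To $(n_j,l_j,\iota_j)$ we associate the function $g_j(T,X)$ given by
\[
\hat g_j=\frac{\chi(2^{-l_j}\omega_{n_j})}{2i\tau_j}\,(V^{\iota_j})_{n_j}.
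\]
The Fourier transforms of $\Pi_{\le R}\psi^{a_j}$ and $\partial_T\Pi_{\le R}\psi^{a_j}$ are then $\sum\varphi_j\hat g_j$ and $\sum i\tau_j\varphi_j\hat g_j$. The sums run over the moderate number of choices of $(n_j,l_j,\iota_j)$. So the third piece in Step 1 is a sum of moderately many terms $B_{\mathfrak q}(g_1,g_2)$, where, up to a normalizing constant,
\[
B_{\mathfrak q}(g_1,g_2):=\iint e^{i(\eta_1+\eta_2)\cdot X}\,\mathfrak q(\eta_1,\eta_2,Y)\,\hat g_1(\eta_1)\hat g_2(\eta_2)\,d\eta_1d\eta_2 .
\]
Let $\dot g_j:=(\partial_T-i\tau_j(D_X))g_j$, and let $g_j^\sharp$ have Fourier transform $e^{iT\tau_j}\nabla_{\eta_j}(e^{-iT\tau_j}\hat g_j)$. The bound on $\mathcal Y_{N_2+3}$, Lemma \ref{lm:2d}, \eqref{eq:profile} and Lemma \ref{lm:product} give
\begin{equation}\label{eq:packets}
|g_j|_{L^2}+|g_j^\sharp|_{L^2}+T|g_j|_{L^\infty}+T|\dot g_j|_{L^2}\lesssim R^C\eps T^\delta .
\end{equation}

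Suppose that a symbol $\mathfrak n$ is supported in $\Sigma_4$, and that its $\eta$-derivatives are moderate in $L^2(Y^{\alpha-1}dY)$. Then its inverse Fourier transform is moderate in $L^1(\R^4;L^2(Y^{\alpha-1}dY))$. By Minkowski's inequality,
\begin{equation}\label{eq:bilinear}
\norm{B_{\mathfrak n}(g,g')}\lesssim R^C\min\bigl\{|g|_{L^2}|g'|_{L^\infty},\ |g|_{L^\infty}|g'|_{L^2}\bigr\}.
\end{equation}
Since $AB_{\mathfrak m}=B_{A_k\mathfrak m}$, the same bound holds for $\Lambda B_{\mathfrak m}$. It therefore holds for $\mathcal B:=iB_{\tau\mathfrak m}+i\Lambda B_{\mathfrak m}$.

\emph{Step 3: integration by parts.} We insert \eqref{eq:division} into $B_{\mathfrak q}$. For the first term, a direct computation gives
\[
B_{(A_k-\tau^2)\mathfrak m}(g_1,g_2)=(\partial_T-i\Lambda)\mathcal B(g_1,g_2)-\mathcal B(\dot g_1,g_2)-\mathcal B(g_1,\dot g_2).
\]
For the second term, note that $\nabla_{\eta_1}-\nabla_{\eta_2}$ multiplies $e^{i(k\cdot X+T\tau)}$ by $iT(\xi_1-\xi_2)$. Hence
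\[
B_{(\xi_1-\xi_2)\cdot\mathfrak r}(g_1,g_2)=\frac iT\Bigl(B_{(\nabla_{\eta_1}-\nabla_{\eta_2})\cdot\mathfrak r}(g_1,g_2)+B_{\mathfrak r}(g_1^\sharp,g_2)-B_{\mathfrak r}(g_1,g_2^\sharp)\Bigr).
\]
By \eqref{eq:packets} and \eqref{eq:bilinear}, we have $\norm{\mathcal B(g_1,g_2)}\lesssim R^C\eps^2T^{2\delta-1}$ and
\[
\bigl\|e^{-iT\Lambda}B_{\mathfrak q}(g_1,g_2)-\partial_T\bigl(e^{-iT\Lambda}\mathcal B(g_1,g_2)\bigr)\bigr\|\lesssim R^C\eps^2T^{2\delta-2}.
\]
We integrate in time and sum all contributions. For some $C_1=C_1(\alpha)$, this gives
\[
\norm{f^a(T_2)-f^a(T_1)}\lesssim\eps T_1^{2\delta}\bigl(R^{-c_0}+R^{C_1}T_1^{-1}\bigr).
\]
The choice $R=T_1^{1/(C_1+c_0)}$ proves the proposition, with $\theta=c_0/(C_1+c_0)$.
\end{proof}

\subsection{Stability}

\begin{proof}[Proof of Proposition \ref{prop:apriori}]
Fix $\eps_1$ so small that the preceding arguments apply and that $\delta\le\theta/(4N)$. Put $\theta':=\theta/(2N)$. Let $|a|+j\le N_2-1$. By Proposition \ref{prop:regularity} and \eqref{eq:equivalence}, $\norm{\Lambda^{j+1}f^a}\lesssim\eps(1+T)^\delta$. Interpolating with Proposition \ref{prop:cauchy}, we obtain
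\begin{equation}\label{eq:cauchy}
\norm{\Lambda^j(f^a(T_2)-f^a(T_1))}\lesssim\eps T_1^{2\delta-\theta/(j+1)}\le\eps T_1^{-\theta'},\qquad1\le T_1\le T_2\le2T_1 .
\end{equation}
We sum over dyadic intervals, and use Proposition \ref{prop:regularity} for $T\le1$. By \eqref{eq:equivalence}, this gives $\norm{\dbl\psi_{N_2}}\lesssim\eps$. Then \eqref{eq:Y} and \eqref{eq:decay-Y} give $\cD\le C\eps/(1+T)$.

If $C\eps\le\eps_1/2$, this improves \eqref{eq:bootstrap}. By continuity, it holds on all of $[0,T^*]$. The bound on $\cE$ is Proposition \ref{prop:energy} with $\eps_1$ replaced by $C\eps$.
\end{proof}

\section{Global well-posedness}\label{sec:global}

The surfaces $t=\mathrm{const}$ and $T=\mathrm{const}$ are different. To pass from one family to the other, we need a local existence time that does not depend on the size of the support.

\subsection{Uniqueness and local theory}

We begin with finite speed of propagation. The proof is a relative entropy argument; compare \cite{Da} and, for physical vacuum, \cite{LXZ14}.

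\begin{lemma}\label{lm:dependence}
Consider two solutions of \eqref{eq:potential} near a truncated cone
\[
\{0\le t-t_0\le t_1,\ \ |(x,y)-(x_0,y_0)|\le r-c(t-t_0)\}.
\]
Assume that each is smooth up to its vacuum boundary, if there is one, and that $\nabla h_j\ne0$ there. Suppose that $c>C_\alpha\sup_j\sup(|u_j|+\sqrt{h_j})$ on the cone, where $C_\alpha$ is a sufficiently large constant. If the gas regions and the pairs $(h_j,u_j)$ agree on the base, then they agree in the cone. The same holds backwards in time.
\end{lemma}

\begin{proof}
It suffices to prove agreement for a short time after any time at which it holds. Extend $\phi_2$ smoothly across the vacuum boundary, and define $h_2$ and $u_2$ there by \eqref{eq:potential}. For a short time, the extension covers the first gas region. Outside the second gas region, $h_2$ is negative and small, and $|E(\phi_2)|\le C|h_2|$. The second equation in \eqref{eq:hu} holds for $(h_2,u_2)$ everywhere.

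Put $h_1=0$ in the vacuum of the first flow. Let $\rho_j=(h_j)_+^\alpha$, $\tilde u=u_1-u_2$, and
\[
\mathfrak e_0=\int_{(h_2)_+}^{h_1}\alpha s^{\alpha-1}(s-h_2)\,ds\ge0,\qquad\mathfrak e=\tfrac12\rho_1|\tilde u|^2+\mathfrak e_0 .
\]
Then $d\mathfrak e_0=(h_1-h_2)\,d\rho_1-(\rho_1-\rho_2)\,dh_2$, and the equations give
\[
\partial_t\mathfrak e+\dv\Bigl(\mathfrak eu_2+\rho_1\tilde u\bigl(\tfrac12|\tilde u|^2+h_1-h_2\bigr)\Bigr)=-\rho_1\nabla u_2(\tilde u,\tilde u)-\tfrac1\alpha\mathfrak e_0\,\dv u_2-\tfrac1\alpha\rho_1E(\phi_2).
\]
This holds in the sense of distributions, since $\rho_j\in W^{1,1}_{\rm loc}$. Where $h_2<0$, we have $\rho_1|h_2|\le\mathfrak e_0$. So the right-hand side is $O(\mathfrak e)$.

Next, $\rho_1(h_1-h_2)^2\lesssim(h_1+|h_2|)\,\mathfrak e_0$. This is seen by treating separately the cases $h_2\le h_1/2$, $h_1/2\le h_2\le2h_1$ and $h_2\ge2h_1$. Hence the flux is bounded by $c\,\mathfrak e$. Integration over the cone and Gr\"onwall's inequality give $\mathfrak e=0$.
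\end{proof}

We rely on the local theory of Ifrim and Tataru \cite[Theorems 1--4]{IT} for \eqref{eq:hu} without gravity. They prove local well-posedness, including continuous dependence, in weighted Sobolev spaces $\mathbf H^{2k}$ for every $2k>5+\alpha$. They also show that a solution continues in each of these spaces as long as certain control norms stay bounded, and these are dominated by the $C^2$ norm of $(h,u)$. On a bounded domain, $\mathbf H^{2k}$ contains $C^{2k}$, and it embeds in $C^m$ when $k$ is large. We use the following consequence.

\medskip
\noindent\textbf{(LWP)} \emph{Let $\bar h\in C^\infty(\R^3)$ tend to $-\infty$ at infinity, with $\nabla\bar h\ne0$ on $\{\bar h=0\}$. For every $m$, there are $K$, $C$ and $t_*>0$ with the following property. Smooth data that are sufficiently close to $(\bar h,0)$ in $C^K$, restricted to $\{h>0\}$, generate a solution for $|t|\le t_*$. It is smooth up to the vacuum boundary, where $\nabla h\ne0$, and its space-time $C^m$ norm is at most $C$.}
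\medskip

Gravity is restored by passing to $(h,u+t\vec e_3)(t,x,y-t^2/2)$. We also recall how the potential is recovered. If $u=\nabla\phi$ initially, define $\phi$ at other times by $U\phi=y-h+\frac12|u|^2$. Then $\nabla\phi-u$ solves a homogeneous linear transport equation. So $u=\nabla\phi$ at all times, and \eqref{eq:potential} holds.

We measure data by
\[
\mathcal S_K(t):=\sup_{\Omega(t)}\sum_{|\beta|\le K}\sigma^{|\beta|}\bigl(|\partial^\beta u|+\sigma^{-1}|\partial^\beta(h-y)|\bigr).
\]
When this is small, $\sigma^2\approx1+|y|$.

\begin{proposition}\label{prop:local}
For each $m\ge2$, there are $K_m$, $C$, $t_*>0$ and $\eps_*>0$, depending only on $m$ and $\alpha$, with the following property. Consider smooth potential data at time $t_0$, given below a smooth graph on which $h=0$, and equal to the equilibrium outside a bounded set. If $\mathcal S:=\mathcal S_{K_m}(t_0)\le\eps_*$, then they generate a smooth flow for $|t-t_0|\le t_*$, and
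\begin{equation}\label{eq:local}
\sigma^{-1}[\phi]_m\le C(\mathcal S+|t-t_0|).
\end{equation}
\end{proposition}

\begin{proof}
Let $t_0=0$. We solve the problem in balls of radius comparable to $\sigma$, and glue the solutions.

\emph{Near the surface.} Consider the ball of radius $4$ about a point $(x_0,0)$. Let $\chi_0$ be a cutoff equal to $1$ on it, supported in the concentric ball of radius $5$. Let $b\ge0$ be smooth, convex and superlinear, with $b=0$ on the larger ball. The function $\bar h=y-b$ is concave and somewhere positive, so (LWP) applies to it. By translation invariance, the constants do not depend on $x_0$.

Extend $h-y$ and $\phi$ smoothly across the surface, by a bounded extension operator \cite{Se}. Solve with the data
\[
\bar h+\chi_0(h-y),\qquad\nabla\bigl(\chi_0(\phi-\phi(x_0,1))\bigr).
\]
For $K_m$ large, these are $O(\mathcal S)$-close to $(\bar h,0)$ in the norm required by (LWP). The derivatives of the resulting potential of orders $1,\dots,m+1$ are bounded. In the ball of radius $4$, those of orders $1,\dots,m$ are $O(\mathcal S)$ at $t=0$, by the equations. Integrating along particle paths, we get \eqref{eq:local} in the ball of radius $3$, if $t_*$ is small.

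\emph{In the interior.} Consider the ball of radius $\sqrt{y_0}/2$ about $(x_0,y_0)$, where $y_0\ge1$. Set $(x,y)=(x_0,y_0)+\sqrt{y_0}\,(x',y')$, $h-y=y_0q'$ and $u=\sqrt{y_0}\,u'$. Then \eqref{eq:hu} becomes
\[
(\partial_t+u'\cdot\nabla)q'+y_0^{-1/2}u_3'+\tfrac1\alpha(H+q')\dv u'=0,\qquad(\partial_t+u'\cdot\nabla)u'+\nabla q'=0,
\]
with $H=1+y_0^{-1/2}y'$. Extend $H$ from the ball to a function with values in $[\frac14,2]$ and uniformly bounded derivatives. Cut off $q'$ and the potential outside a slightly larger ball, as above. The data are $O(\mathcal S/\sqrt{y_0})$ in $H^{K_m}(\R^3)$.

This system is symmetrizable hyperbolic, and zero is a solution. By the classical theory \cite{Ka}, there is a smooth solution for $|t|\le1$, which is $O(\mathcal S/\sqrt{y_0})$ in $H^{K_m}$. For $K_m\ge m+3$, this gives $\sigma^{-1}[\phi]_m\lesssim\mathcal S$ in the ball.

\emph{Gluing.} In each ball, $|u|+\sqrt h$ is bounded by a constant times the radius. Balls that meet have comparable radii. So for small $t_*$, Lemma \ref{lm:dependence} shows that the solutions agree on the overlaps of the balls of half the radius. These smaller balls cover $\{y\ge-1\}$. Outside a bounded set, all the local solutions equal the equilibrium. By \eqref{eq:local}, $\nabla h$ is close to $\vec e_3$, so the vacuum boundary remains a graph.
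\end{proof}

\subsection{Continuation for all time}

\begin{lemma}\label{lm:diffeo}
There is $\eps_2\in(0,\frac1{32}]$ with the following property. Suppose that a smooth flow on $[t',t'']$ satisfies $\sigma^{-1}[\phi]_2\le\eps_2$ and $|w|\le w_0<(t''-t')/2$. Then $\mathbf x\mapsto\mathbf X$ is a diffeomorphism of the closed space-time gas region onto its image. The image contains $(t'+w_0,t''-w_0)\times\mathbb H$.
\end{lemma}

\begin{proof}
In the rescaled variables of section \ref{sec:prelim}, the map moves points by $O(\eps_2)$, and its derivative is $I+O(\eps_2)$. Two points with the same image have the same value of $\sigma$, and their rescaled distance is $O(\eps_2)$. Since the surface is a uniformly Lipschitz graph, they can be joined in the gas region by a path whose length is comparable to their distance. For small $\eps_2$, they must therefore coincide.

The map is the identity outside a bounded set. It sends the surface into $\{Y=0\}$ and the gas into $\{Y>0\}$. It sends the faces $t=t'$ and $t=t''$ outside the connected set $(t'+w_0,t''-w_0)\times\mathbb H$. So the image meets this set in a nonempty, relatively open and closed subset.
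\end{proof}

\begin{proposition}\label{prop:global}
Under the assumptions of Theorem \ref{thm:global}, there is a smooth flow for all $t\ge0$ that satisfies \eqref{eq:decay}. The function $\psi$ is defined for all $T\ge0$, and it satisfies the conclusions of Proposition \ref{prop:apriori} and \eqref{eq:cauchy}, with constants depending also on $r_0$.
\end{proposition}

\begin{proof}
Take $C$, $t_*$ and $\eps_*$ from Proposition \ref{prop:local} with $m=2$. Reduce $t_*$ and $\eps_*$ so that $C(\eps_*+t_*)\le\eps_2$ and $\eps_*\le t_*/16$. If $\mathcal S_{K_2}(t_0)\le\eps_*$, then the flow exists for $|t-t_0|\le t_*$, and on this interval
\begin{equation}\label{eq:step}
\sigma^{-1}[\phi]_2\le\eps_2,\qquad|Uw|\le2\eps_2,\qquad|w|\le\eps_*+2\eps_2t_*\le t_*/8 .
\end{equation}
Let $K=\max\{K_2,K_{N+1}\}$ and $t_j=jt_*/2$. We prove by induction that $\mathcal S_{K_2}(t_j)\le\eps_*$ for all $j\ge0$. For $j=0$, this holds when $\eps_0$ is small.

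Suppose that it holds for $t_0,\dots,t_j$. By Lemma \ref{lm:dependence}, the local flows form one smooth flow on $[-t_*,t_j+t_*]$, and it satisfies \eqref{eq:step}. By Lemma \ref{lm:diffeo}, $\psi$ is a smooth, compactly supported solution of \eqref{eq:main} for $0\le T\le T^*:=t_j+\frac34t_*$.

On $T=0$, we have $|t|=|w|\le\eps+2\eps_2|t|$, so $|t|\lesssim\eps$. Proposition \ref{prop:local} with $m=N+1$ and \eqref{eq:comparable} then give $\sigma^{-1}[\psi]_{N+1}\lesssim\eps$ on $T=0$. The support there is bounded in terms of $r_0$. Hence $\cE(0)^{1/2}+\cD(0)\lesssim\eps$. Proposition \ref{prop:apriori} now gives $\cD(T)\lesssim\eps/(1+T)$ on $[0,T^*]$, with a constant independent of $j$.

The slice $t=t_{j+1}$ is mapped into $\{0\le T\le T^*\}$. Since $N_1\ge2K_2+2$, \eqref{eq:brackets} and \eqref{eq:comparable} give $\sigma^{-1}[\phi]_{K_2+1}\lesssim\eps$ on this slice. As $h-y=-\phi_t-\frac12|u|^2$, we obtain $\mathcal S_{K_2}(t_{j+1})\lesssim\eps$. For small $\eps_0$, this closes the induction.

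Finally, $\sigma^{-1}[\phi]_2\lesssim\eps/(1+t)$ for all $t\ge0$. Where $T\ge0$, this follows from the bound on $\cD$. Where $T<0\le t$, we have $t\lesssim\eps$, and it follows from \eqref{eq:local}. On the surface, $\zeta=y-h$ and $\nabla_x\zeta=-\nabla_xh/\partial_yh$. This proves \eqref{eq:decay}.
\end{proof}

\section{Scattering and sharpness of the decay rate}\label{sec:scattering}

\begin{proposition}\label{prop:scattering}
The solution in Proposition \ref{prop:global} has the asymptotic properties stated in Theorem \ref{thm:scattering}.
\end{proposition}

\begin{proof}
Let $f$ be the profile that corresponds to the empty word. By \eqref{eq:cauchy}, it has a limit $f_\infty$, and
\begin{equation}\label{eq:limit}
\norm{(1+\Lambda)^{M_0}(f(T)-f_\infty)}\lesssim\eps(1+T)^{-\theta'} .
\end{equation}
The scattering statement follows, with $\psi_\infty$ defined by $(\partial_T+i\Lambda)\psi_\infty=e^{iT\Lambda}f_\infty$.

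Suppose that $f_\infty=0$. Then \eqref{eq:limit} and Lemma \ref{lm:elliptic} give $I[\partial_{X_1}\psi]\lesssim(1+T)^{-2\theta'}$. On the other hand, $F'(\psi)\partial_{X_1}\psi=0$. So Proposition \ref{prop:basic} gives
\[
\Bigl|\frac d{dT}I[\partial_{X_1}\psi]\Bigr|\le\frac{C\eps}{1+T}\,I[\partial_{X_1}\psi].
\]
When $C\eps<2\theta'$, these two facts force $I[\partial_{X_1}\psi]\equiv0$. Since $\psi$ has compact support in space, it vanishes. By Lemma \ref{lm:dependence}, the flow is then the equilibrium.

Now suppose that $f_\infty\ne0$. Since $e_n(k,0)\ne0$, there are $n_0$ and $\hat g\in C_c^\infty(\R^2\setminus\{0\})$ such that
\[
c_*:=\int(f_\infty)_{n_0}(k)\,e_{n_0}(k,0)\,\overline{\hat g(k)}\,dk\ne0 .
\]
The Fourier transform of $\psi_T(T,\cdot,0)$ is $\frac12\sum_n\bigl(e^{iT\omega_n}f_n+e^{-iT\omega_n}(\bar f)_n\bigr)e_n(k,0)$. We pair it with $e^{iT\omega_{n_0}}\hat g$. On the support of $\hat g$, Lemma \ref{lm:eigen} gives $\sum_n(1+\omega_n)^{-2M_0}|e_n(k,0)|^2\lesssim1$. By \eqref{eq:limit}, we may therefore replace $f$ by $f_\infty$ and pass to the limit term by term. By the Riemann--Lebesgue lemma, the pairing tends to $c_*/2$.

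The function $g_T=e^{iT\omega_{n_0}(D_X)}g$ satisfies $|g_T|_{L^1}^2\lesssim|g_T|_{L^2}\,\bigl||X|^2g_T\bigr|_{L^2}=O(T^2)$. Hence
\[
\liminf_{T\to\infty}T\,|\psi_T(T,\cdot,0)|_{L^\infty}>0 .
\]
On $Y=0$, \eqref{eq:inverse} gives $\zeta=\psi_T+\frac12|\nabla\psi|^2=\psi_T+O(T^{-2})$ and $t=T+O(T^{-1})$. It follows that $\limsup_{t\to\infty}t\,|\zeta(t)|_{L^\infty}>0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} S. Alinhac. Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels. \emph{Comm. Partial Differential Equations} 14 (1989), 173--230.

\bibitem{CG} G. F. Carrier and H. P. Greenspan. Water waves of finite amplitude on a sloping beach. \emph{J. Fluid Mech.} 4 (1958), 97--109.

\bibitem{CZZ} G.-Q. G. Chen, J. Zhang, and S. Zhu. Global well-posedness of the vacuum free boundary problem for the degenerate compressible Navier--Stokes equations with large data of spherical symmetry. arXiv:2601.06620.

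\bibitem{CM} D. Christodoulou and S. Miao. \emph{Compressible Flow and Euler's Equations}. International Press, 2014.

\bibitem{CS} D. Coutand and S. Shkoller. Well-posedness in smooth function spaces for the moving-boundary three-dimensional compressible Euler equations in physical vacuum. \emph{Arch. Ration. Mech. Anal.} 206 (2012), 515--616.

\bibitem{Da} C. M. Dafermos. The second law of thermodynamics and stability. \emph{Arch. Ration. Mech. Anal.} 70 (1979), 167--179.

\bibitem{GMS} P. Germain, N. Masmoudi, and J. Shatah. Global solutions for the gravity water waves equation in dimension 3. \emph{Ann. of Math.} 175 (2012), 691--754.

\bibitem{GP} C. Gundlach and C. Please. Generic behaviour of nonlinear sound waves near the surface of a star: smooth solutions. arXiv:0901.4928.

\bibitem{HJ} M. Had\v zi\'c and J. Jang. Expanding large global solutions of the equations of compressible fluid mechanics. \emph{Invent. Math.} 214 (2018), 1205--1266.

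\bibitem{IT} M. Ifrim and D. Tataru. The compressible Euler equations in a physical vacuum: a comprehensive Eulerian approach. \emph{Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire} 41 (2024), 405--495. Theorems are numbered as in arXiv:2007.05668.

\bibitem{JM} J. Jang and N. Masmoudi. Well-posedness of compressible Euler equations in a physical vacuum. \emph{Comm. Pure Appl. Math.} 68 (2015), 61--111.

\bibitem{Ka} T. Kato. The Cauchy problem for quasi-linear symmetric hyperbolic systems. \emph{Arch. Ration. Mech. Anal.} 58 (1975), 181--205.

\bibitem{KPO} J. T. Kirby, U. Putrevu, and H. T. \"Ozkan-Haller. Evolution equations for edge waves and shear waves on longshore uniform beaches. In \emph{Coastal Engineering 1998}, ASCE.

\bibitem{Kl} S. Klainerman. Uniform decay estimates and the Lorentz invariance of the classical wave equation. \emph{Comm. Pure Appl. Math.} 38 (1985), 321--332.

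\bibitem{Lamb} H. Lamb. On atmospheric oscillations. \emph{Proc. Roy. Soc. London A} 84 (1911), 551--572.

\bibitem{Liu} T.-P. Liu. Compressible flow with damping and vacuum. \emph{Japan J. Indust. Appl. Math.} 13 (1996), 25--32.

\bibitem{LTX} X. Liu, E. S. Titi, and Z. Xin. Asymptotic stability of the equilibrium for the free boundary problem of a compressible atmospheric primitive model with physical vacuum. arXiv:2406.19259.

\bibitem{LXZ14} T. Luo, Z. Xin, and H. Zeng. Well-posedness for the motion of physical vacuum of the three-dimensional compressible Euler equations with or without self-gravitation. \emph{Arch. Ration. Mech. Anal.} 213 (2014), 763--831.

\bibitem{LXZ16} T. Luo, Z. Xin, and H. Zeng. On nonlinear asymptotic stability of the Lane--Emden solutions for the viscous gaseous star problem. \emph{Adv. Math.} 291 (2016), 90--182.

\bibitem{Se} R. T. Seeley. Extension of $C^\infty$ functions defined in a half space. \emph{Proc. Amer. Math. Soc.} 15 (1964), 625--626.

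\bibitem{Sh} J. Shatah. Normal forms and quadratic nonlinear Klein--Gordon equations. \emph{Comm. Pure Appl. Math.} 38 (1985), 685--696.

\bibitem{SS} S. Shkoller and T. C. Sideris. Global existence of near-affine solutions to the compressible Euler equations. \emph{Arch. Ration. Mech. Anal.} 234 (2019), 115--180.

\bibitem{Sid85} T. C. Sideris. Formation of singularities in three-dimensional compressible fluids. \emph{Comm. Math. Phys.} 101 (1985), 475--485.

\bibitem{Sid17} T. C. Sideris. Global existence and asymptotic behavior of affine motion of 3D ideal fluids surrounded by vacuum. \emph{Arch. Ration. Mech. Anal.} 225 (2017), 141--176.

\bibitem{St} E. M. Stein. \emph{Harmonic Analysis}. Princeton University Press, 1993.

\bibitem{Sz} G. Szeg\H o. \emph{Orthogonal Polynomials}, 4th edition. American Mathematical Society, 1975.

\bibitem{Wu} S. Wu. Global wellposedness of the 3-D full water wave problem. \emph{Invent. Math.} 184 (2011), 125--220.

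\bibitem{Zeng} H. Zeng. Global solution to the physical vacuum problem of compressible Euler equations with damping and gravity. \emph{SIAM J. Math. Anal.} 55 (2023); arXiv:2110.14909.

\bibitem{Zo} T. Z\"ochling. Local smooth solutions of the free-boundary compressible primitive equations with physical vacuum. arXiv:2609.18387.

\end{thebibliography}

\end{document}
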